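\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ot}{\widetilde O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\title{Distance Preservers Below the $n^{2/3}p^{2/3}$ Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A distance preserver for $p$ pairs of vertices in an $n$-vertex undirected unweighted graph is a subgraph in which each of these pairs keeps its distance. Bodwin and Vassilevska Williams conjectured that $O(n^{2/3}p^{2/3}+n)$ edges always suffice. We prove a bound of $\Ot(n^{2/3+\varepsilon}p^{2/3-2\varepsilon})$ with $\varepsilon=1/1155$ for $n^{1/2}\le p\le n^{3/2}$, and a bound of $\Ot(n^{5/6}p^{1/2}+n^{5/8}p^{11/16})$ for $p\ge n$. This improves the recent $O(n^{8/9}p^{4/9})$ bound of Chen, Chen, Tan and Yang. It proves the conjecture for all $p\ge n^{1/2}\log^c n$, where $c$ is an absolute constant, and up to a polylogarithmic factor in the remaining range. It also shows that the conjectured bound is not tight, and that unweighted graphs have polynomially sparser preservers than weighted graphs.
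\end{abstract}

\tableofcontents

\section{Introduction}

Consider an undirected unweighted graph $G$ on $n$ vertices and a set $P$ of $p$ vertex pairs, called \emph{demands}. A \emph{distance preserver} of $(G,P)$ is a subgraph in which every demand has the same distance as in $G$. It is \emph{minimal} if it loses this property when any edge is deleted. We ask how many edges a preserver needs in the worst case, in terms of $n$ and $p$.

Coppersmith and Elkin~\cite{CE06} introduced the problem and proved the bound $O(\min\{n+n^{1/2}p,\,np^{1/2}\})$, which settles the range $p\le n^{1/2}$. They also showed that \emph{weighted} graphs can require $\Omega(n^{2/3}p^{2/3})$ edges. For unweighted graphs, Bodwin and Vassilevska Williams~\cite{BVW21} proved the bound $O(n^{2/3}p^{2/3}+np^{1/3})$. They conjectured that the second term can be replaced by $n$, a question that concerns only the range $n^{1/2}<p<n$. The first progress on it is the recent work of Chen, Chen, Tan and Yang~\cite{CCTY26}. They obtained $O(n^{8/9}p^{4/9})$ edges in this range, and $O(n^{5/6}p^{1/2})$ edges when the demand paths are edge-disjoint and $n^{2/3}\le p\le n$.

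Our main result goes below the conjectured bound. The notation $\Ot$ hides a fixed power of $\log n$.

\begin{theorem}\label{thm:main}
Let $\varepsilon=1/1155$. If $G$ is an $n$-vertex undirected unweighted graph and $P$ is a set of $p$ demands with $n^{1/2}\le p\le n^{3/2}$, then every minimal distance preserver of $(G,P)$ has
\[
 \Ot\big(n^{2/3+\varepsilon}p^{2/3-2\varepsilon}\big)
 =\Ot\big(n^{2/3}p^{2/3}\,(p^2/n)^{-\varepsilon}\big)
\]
edges.
\end{theorem}

One step of the proof already gives a saving when there are many demands.

\begin{theorem}\label{thm:many}
If $p\ge n$, every minimal distance preserver has $\Ot(n^{5/6}p^{1/2}+n^{5/8}p^{11/16})$ edges.
\end{theorem}

The factor $(p^2/n)^{-\varepsilon}$ absorbs the logarithms as soon as $p/n^{1/2}$ is a large enough power of $\log n$. Using \cite{CE06} for $p\le n^{1/2}$ and \cite{BVW21} for $p\ge n$, we obtain the following.

\begin{corollary}\label{cor:conj}
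For every $p$, there is a distance preserver with $\Ot(n^{2/3}p^{2/3}+n)$ edges. There is an absolute constant $c$ such that $O(n^{2/3}p^{2/3}+n)$ edges suffice whenever $p$ lies outside the interval $(n^{1/2},\,n^{1/2}\log^c n)$.
\end{corollary}

\paragraph{Comparison with previous bounds.}
For every fixed $\gamma>0$ and $n^{1/2+\gamma}\le p\le n^{2-\gamma}$, Theorems~\ref{thm:main} and~\ref{thm:many} give a bound polynomially smaller than $n^{2/3}p^{2/3}$. Throughout this range they therefore improve the bounds of \cite{CE06,BVW21,CCTY26}, and they separate unweighted from weighted graphs. Table~\ref{tab} lists some values.

\begin{table}[h]
\centering
\begin{tabular}{cccc}
\toprule
$\log_n p$ & Previous bound & Conjectured bound & This paper\\
\midrule
$0.60$ & $1.1000$ \cite{CE06} & $1.0667$ & $1.0665$\\
$0.70$ & $1.2000$ \cite{CE06,CCTY26} & $1.1333$ & $1.1330$\\
$0.85$ & $1.2667$ \cite{CCTY26} & $1.2333$ & $1.2327$\\
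$1.00$ & $1.3333$ \cite{BVW21} & $1.3333$ & $1.3325$\\
$1.50$ & $1.6667$ \cite{BVW21} & $1.6667$ & $1.6563$\\
\bottomrule
\end{tabular}
\caption{The exponent of $n$ in the number of edges.}\label{tab}
\end{table}

Two questions remain open. For $n^{1/2}<p<n^{1/2}\log^c n$, we prove the conjecture only up to a polylogarithmic factor, because our saving is a power of the average degree and is too small there to pay for the logarithms. We also do not determine the true exponent. We have not optimized $\varepsilon$, and the best lower bound we know for $n^{1/2}\le p\le n$ is $\Omega(n^{4/5}p^{2/5})$~\cite{CE06}.

\paragraph{Applications to additive spanners.}
A pairwise $+\beta$ spanner may lengthen each demand by at most $\beta$. For $n^{1/2}\le p\le n^{7/8}$, our exact preservers are smaller, up to logarithms, than the $O(n+n^{9/10}p^{2/5})$-edge $+2$ spanners of~\cite{CCTY26}. We also obtain $+4$ spanners with $\Ot(n+n^{10/11}p^{4/11})$ edges, improving their bound $O(n+n^{24/25}p^{8/25})$ for $n^{1/2}<p<n^{7/6}$.

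\paragraph{Related Work.}
Bodwin~\cite{Bod21} used Ruzsa--Szemer\'edi graphs to obtain a subpolynomial saving for $p$ close to $n^2$. For directed unweighted graphs, Hoppenworth, Xu and Xu~\cite{HXX25} proved the bound $\Ot(n^{5/6}p^{2/3}+n)$. \emph{Reachability preservers} keep only the existence of a directed path for each demand. Abboud and Bodwin~\cite{AB18} bounded their size by $O(n^{2/3}p^{2/3}+n)$, and this was improved by Bodwin, Hoppenworth and Trabelsi~\cite{BHT23} and by Bodwin and Le~\cite{BL25}. Our proof is a reduction to reachability preservers, and the theorem of~\cite{BHT23} is the source of our power saving. We also borrow essential-edge labels and the use of integer distance differences from~\cite{BVW21}, and a ball-growth lemma from~\cite{CCTY26}.

\paragraph{Organization.}
Section~\ref{sec:overview} sketches the argument and Section~\ref{sec:prelim} sets up notation. Section~\ref{sec:warm} proves a local volume bound and deduces Theorem~\ref{thm:many}. Section~\ref{sec:tech} contains the remaining tools, and Section~\ref{sec:proof} proves Theorem~\ref{thm:main}. Section~\ref{sec:spanner} treats additive spanners.

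\section{Technical Overview}\label{sec:overview}

This section is informal, and the proofs do not depend on it.

\subsection*{Counting the lines near a line}

Fix a shortest path for each demand and call it a \emph{line}. Suppose for now that the lines are edge-disjoint, that each has $\ell$ edges, and that all degrees are about $d$. Then $p\ell\approx nd$, and the conjecture says that $p=\Omega(d^2\ell)$. About $d^2$ lines pass within distance one of any vertex. The conjecture would therefore follow if, walking along a line $\pi$, we saw mostly new lines at each step. These close approaches play the role of crossings in Sz\'ekely's proof of the Szemer\'edi--Trotter theorem~\cite{Sze97}.

\subsection*{Lines that return}

If $p\ll d^2\ell$, a typical line near $\pi$ approaches it many times. Between two approaches it runs parallel to $\pi$: along all but a few of its edges, the distance from the start of $\pi$ increases. Call a path \emph{flat} if that distance increases along every edge. A concatenation of flat paths is a shortest path, so the flat pieces form a reachability preserver with no redundant edge. Known bounds then force these pieces to cover many vertices.

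The covered vertices may be far from $\pi$, but $\pi$ can be rerouted through any of them at a small additive cost. Lines through them thus approach $\pi$ in a weaker sense, within a longer window of $\pi$. After passing to a densest subconfiguration, many vertices always carry many lines. So we again find far more than $p$ approaches, now in longer windows. Repeating the argument eventually produces a window longer than $\pi$, a contradiction.

\subsection*{Shared edges and the power saving}

In general each line owns only some of its edges. A line parallel to $\pi$ may own far fewer edges than $\pi$ does on the same stretch, and then it covers too few vertices. In that case we exchange the roles of the two lines. Lemma~\ref{lem:link} keeps the rerouting cost under control in both directions.

For the power saving, we start from clusters whose radius is a small power of $d$. Short segments already cover more vertices than the conjecture requires (Lemma~\ref{lem:local}), so clusters carry more lines than it requires. For long segments, the saving in~\cite{BHT23} outweighs the larger rerouting cost.

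\section{Preliminaries}\label{sec:prelim}

We assume that $n$ is large and put $L=\lfloor\log_2n\rfloor+1$. We write $A\lesssim B$ if $A\le CL^CB$ for an absolute constant $C$. Trivial and unreachable demands are discarded; we use only that at most $p\le n^2$ demands remain.

Fix a minimal preserver $H$ on all $n$ vertices, with $m=nd$ edges. If $H$ is disconnected, join its components in a tree-like way by auxiliary edges. These are not counted in $m$ and change no shortest path inside a component. Let $\rho$ be the resulting metric and $B(x,r)$ the ball of radius $r$ around $x$.

\paragraph{Lines and Marks.}
For each demand, fix a shortest path in $H$ and a direction on it. We call these paths \emph{lines}. By minimality, each edge lies on all shortest paths of some demand. We \emph{assign} the edge to the line of one such demand. A \emph{mark} is a pair $(\pi,v)$ such that the edge by which $\pi$ enters $v$ is assigned to $\pi$. Marks correspond bijectively to the $m$ edges. When the line is understood, we identify a mark with its vertex.

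\begin{observation}\label{obs}
If a subpath of a line contains an edge assigned to that line, then every shortest path between the ends of the subpath contains this edge. In particular, if $x$ precedes a mark $v$ on its line, every shortest $x$--$v$ path ends with the edge of that mark.
\end{observation}

Indeed, a shortest path avoiding the edge could be substituted into the line. The next lemma is the branching argument of Coppersmith and Elkin, stated for subsets of marks.

\begin{lemma}[\cite{CE06}]\label{lem:ce}
A set of marks that uses at most $u$ vertices and $p'$ lines has size at most $2u+p'\sqrt u$.
\end{lemma}
\begin{proof}
Count triples $(\pi,\tau,v)$ such that $(\pi,v)$ and $(\tau,v)$ are in the set and the edge of $(\tau,v)$ is not on $\pi$. A vertex with $a_v$ marks is in at least $a_v(a_v-2)$ triples. A pair $(\pi,\tau)$ is in at most one, since otherwise the subpath of $\pi$ between two such vertices would contradict Observation~\ref{obs} for $\tau$. Thus $\sum_va_v(a_v-2)\le p'^2$, and Cauchy--Schwarz gives the claim.
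\end{proof}

\paragraph{Segments and Slack.}
A \emph{segment} is a nonempty set of marks on one line. Its \emph{span} is the directed subpath from its first mark to its last. Segments are \emph{disjoint} if they share no mark; they may share vertices.

A \emph{potential} is a function $f:V(H)\to\mathbb Z$ with $|f(x)-f(y)|\le\rho(x,y)$. The \emph{slack} of a walk from $x$ to $y$ is its length minus $f(y)-f(x)$. Slack is additive, and each edge contributes $0$, $1$ or $2$. A walk of slack zero is \emph{flat}, and it is necessarily a shortest path. The slack of a segment is the slack of its span.

The \emph{digraph} of a family of disjoint segments has the marked vertices as its vertices. It has an arc from each mark to the next mark of the same segment.

\begin{theorem}[\cite{BHT23}]\label{thm:bht}
For every digraph on $u$ vertices and every set of $q$ ordered pairs, there is a subgraph with $O(u^{3/4}q^{1/2}+u^{5/8}q^{11/16}+u)$ arcs in which each reachable pair remains reachable.
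\end{theorem}

\begin{lemma}[Flat segments]\label{lem:flat}
Suppose $q$ disjoint segments, each with $K\ge2$ marks, are flat for a common potential and have their marks on at most $u$ vertices. Then
\[
 u=\Omega\big(\min\{qK,\ q^{2/3}K^{4/3},\ q^{1/2}K^{8/5}\}\big).
\]
Equivalently, with $\delta=qK/u$, we have $\delta=O(1)$, or $u=\Omega(\delta^2K^2)$, or $u=\Omega(\delta K^{11/5})$.
\end{lemma}
\begin{proof}
A path in the digraph of the family expands to a flat walk in $H$, hence to a shortest path. Let $v_1,\dots,v_K$ be a segment. By Observation~\ref{obs}, the expansion of any path from $v_1$ to $v_i$, $i>1$, ends with the edge of the mark $v_i$. Its last arc is therefore the arc $v_{i-1}v_i$ of this segment. By induction, the segment is the only path from $v_1$ to $v_K$. The same argument excludes parallel arcs. So all $q(K-1)$ arcs are needed to preserve reachability between the ends of the $q$ segments. Apply Theorem~\ref{thm:bht} and rearrange.
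\end{proof}

\section{Warm-up: Many Demands}\label{sec:warm}

We first show that a common potential is not needed when the segments are short compared with the degrees.

\begin{lemma}[Local volume]\label{lem:local}
Suppose $q$ disjoint segments, each with $K\ge2$ marks, have their marks in a set $U$ of $u$ vertices. Suppose each marked vertex has at least $\Delta\ge1$ neighbors in $U$. Then
\[
 u^2\gtrsim qK^3\min\{\Delta/K,\ (\Delta/K)^{1/2},\ K^{1/5}\}.
\]
\end{lemma}
\begin{proof}
By Observation~\ref{obs}, a segment is determined by its first two marked vertices, so $q\le u^2$. This proves the lemma for $K<20L^2$. Assume $K\ge20L^2$.

Call $z\in U$ a \emph{target} of a subpath from $x$ to $y$ of a line if $\rho(x,z)=\rho(x,y)+\rho(y,z)$. Equivalently, the subpath is flat for the potential $-\rho(\cdot,z)$.

\textbf{Find many targets.}
Split a segment into three consecutive blocks of $b=\lfloor K/4\rfloor$ marks, followed by at least $K/4$ further marks. A vertex is adjacent to at most three vertices of a shortest path, so these further marks have at least $\Delta K/12$ neighbors in $U$. If $z$ is adjacent to such a mark $v$, the subpath from the first mark to $v$ has slack at most $2$ for $-\rho(\cdot,z)$. Hence $z$ is a target of one of the three blocks. Some block $w_0,\dots,w_{b-1}$ therefore has at least $\Delta K/36$ targets.

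Let $Y_j$ be the number of targets of the subpath from $w_0$ to $w_j$. These numbers are nonincreasing and lie between $1$ and $n<2^L$. With $h=\lfloor(b-1)/L\rfloor$, there is thus a $j$ with $Y_j\le2Y_{j+h}$. Call $\{w_{j+1},\dots,w_{j+h}\}$ the \emph{tail} of the segment. Grouping by powers of two gives a number $Y\ge\Delta K/72$ and at least $q/L$ segments with
\[
 Y\le Y_{j+h}\le Y_j\le4Y .
\]

\textbf{Choose a common target.}
By averaging, one vertex $z$ is a target of the subpath from $w_0$ to $w_{j+h}$ for $q'\ge qY/(Lu)$ of these segments. Their tails are flat for $-\rho(\cdot,z)$. Consider the digraph of these tails.

Every vertex $v$ of this digraph reaches at most $4Y$ vertices. To see this, take a tail containing $v$ and let $v$ reach $v'$. The walk from $w_0$ through $w_j$ and $v$ to $v'$ is flat, hence shortest. So $v'$ is one of the $Y_j$ targets of the subpath from $w_0$ to $w_j$.

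\textbf{Localize.}
Let $a(v)$ be the number of vertices that reach $v$, including $v$. Put $v$ in class $i$ if $2^i\le a(v)<2^{i+1}$. There are at most $L$ classes, so each tail contains a \emph{piece} of $h'=\lceil h/L\rceil\ge2$ marks in one class. Choose one piece per tail. Some class $i$ has $u_i$ vertices and $q_i\ge q'u_i/u$ pieces, with $q_i>0$.

For a vertex $x$, let $u(x)$ count the class-$i$ vertices reachable from $x$. Let $q(x)$ count the class-$i$ pieces whose first mark is reachable from $x$. Then
\[
 \sum_xu(x)\le2^{i+1}u_i,\qquad \sum_xq(x)\ge2^iq_i .
\]
So some $x$ has $u(x)>0$ and $q(x)/u(x)\ge q'/(2u)$. These $q(x)$ flat pieces lie on $u(x)\le4Y$ vertices. Since $h'\gtrsim K$, their parameter $\delta$ in Lemma~\ref{lem:flat} satisfies $\delta\gtrsim qYK/u^2$. The three alternatives of that lemma are $\delta=O(1)$, $Y\gtrsim\delta^2K^2$ and $Y\gtrsim\delta K^{11/5}$. They give, respectively,
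\[
 u^2\gtrsim qYK,\qquad u^4\gtrsim q^2YK^4,\qquad u^2\gtrsim qK^{16/5}.
\]
Substituting $Y\ge\Delta K/72$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
We may assume $m\ge8p$, since $p\le n^{5/8}p^{11/16}$. Repeatedly delete vertices of degree less than $d/2$. At least $m/2$ edges remain. Divide their marks into segments of $K=\lfloor m/(4p)\rfloor$ marks, discarding fewer than $K$ on each line. This gives at least $p$ segments. Lemma~\ref{lem:local} with $\Delta=d/2$ yields
\[
 n^2\gtrsim p\min\{d(m/p)^2,\ d^{1/2}(m/p)^{5/2},\ (m/p)^{16/5}\}.
\]
Hence $m\lesssim np^{1/3}+n^{5/6}p^{1/2}+n^{5/8}p^{11/16}$. For $p\ge n$, the first term is at most the second.
\end{proof}

\section{Technical Lemmas}\label{sec:tech}

Put
\[
 g=d^{1/128},\qquad R=\lceil g^{11}\rceil .
\]
In this section and the next we assume that
\begin{equation}\label{eq:standing}
 p\ge n^{1/2},\qquad g\ge L,\qquad 8pR\le m .
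\end{equation}
The cases where the last two conditions fail are handled in Section~\ref{sec:close}.

\subsection{Growth of Balls}

The following lemma and its proof are from \cite[Section~5.1]{CCTY26}. We repeat the argument in our notation.

\begin{lemma}\label{lem:growth}
Let $H_0\subseteq H$ have minimum degree at least $\Delta$, and suppose its edges are assigned to lines of length greater than $2R$. Then $|B(x,R)|\ge\Delta R/3$ for every $x\in V(H_0)$.
\end{lemma}
\begin{proof}
Fix $1\le j\le R$. Let $W=V(H_0)\cap B(x,j-1)$, and let $S$ be the set of vertices at distance $j$ from $x$. Fix a shortest-path tree rooted at each vertex of $S$.

The line of an edge $e$ of $H_0[W]$ has an end outside $B(x,j-1)$. Following it through $e$ toward that end, we reach some $w\in S$. By Observation~\ref{obs}, $e$ belongs to the tree of $w$. Hence $H_0[W]$ has at most $|S||W|$ edges. Its minimum degree is at least $\Delta-|S|$, so $|S|\ge\Delta/3$. Sum over $j$.
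\end{proof}

\subsection{Clusters}

\begin{lemma}\label{lem:clusters}
There are positive integers $N,D,k,s$ and $N$ disjoint vertex sets, called \emph{clusters}, with the following properties.
\begin{enumerate}
\item Each cluster has at most $s$ vertices and $\rho$-diameter at most $6R$. Each of its vertices has at least $d/8$ neighbors in it.
\item Each cluster contains $D$ designated segments of $k$ marks, on distinct lines. We call these segments \emph{visits}.
\item With $\kappa=\lceil g^5/k\rceil$,
\begin{equation}\label{eq:clusters}
 Ns\le2n,\qquad NDk\gtrsim nd,\qquad ND^2\gtrsim\kappa gnd^3 .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Delete the edges assigned to lines of length at most $2R$. Then repeatedly delete vertices of degree less than $d/4$. Each step loses at most $m/4$ edges. Let $H_0$ be the result. Choose a maximal set of \emph{centers} in $H_0$ at pairwise distance greater than $2R$. By Lemma~\ref{lem:growth}, there are at most $12n/(dR)$ centers.

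We partition $V(H_0)$ by standard ball carving~\cite{Awe85}. For each center $x$ in turn, let $E_r$ be the number of edges of $H_0$ between unassigned vertices of $B(x,r)$. Since $2^{2L}>n^2$, some $r\in[2R,2R+2L]$ has $E_{r+1}\le2E_r$. Make the unassigned vertices of $B(x,r)$ a part. Every vertex is eventually assigned, and each part has diameter at most $6R$. A new part cuts no more edges than it contains, so at least $m/4$ edges lie inside parts. Keep only these edges, and repeatedly delete vertices of degree less than $d/8$. At least $m/8$ edges, and hence $m/8$ marks, survive.

Now group by powers of two three times: by the number of surviving marks of a line in a part, by the number of selected lines in a part, and by the size of a part. Discarding excess marks and lines gives properties 1 and 2, with all cluster sizes in $(s/2,s]$. It also gives the first two inequalities of~\eqref{eq:clusters}.

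We next show that
\begin{equation}\label{eq:Nk}
 \kappa Nk^2\lesssim n/(dg).
\end{equation}
If $k<g^5$, then $\kappa k^2\le2g^{10}$, and \eqref{eq:Nk} follows from $N\le12n/(dR)$. Otherwise $\kappa=1$. The marks of a visit lie on a shortest path, so $g^5\le k\le6R+1\le d/g^2$. Lemma~\ref{lem:local}, applied to one cluster, gives $s^2\gtrsim Dk^3g$. Thus
\[
 n^2\gtrsim N^2Dk^3g\gtrsim nd\cdot Nk^2g,
\]
which is \eqref{eq:Nk}. Finally, $ND^2=(NDk)^2/(Nk^2)\gtrsim\kappa gnd^3$.
\end{proof}

\subsection{Segments with Small Slack}

\begin{lemma}\label{lem:volume}
Suppose $q$ disjoint segments, each with $K\ge g^5/L^2$ marks, have slack at most $RL^2$ for a common potential. If their marks lie in $N'$ clusters, then
\[
 sN'\gtrsim\min\{qK,\ q^{2/3}K^{4/3}R^{-2/3},\ q^{1/2}K^{3/2}g^{1/2}\}.
\]
\end{lemma}
\begin{proof}
If $K\le g^{126}=d/g^2$, apply Lemma~\ref{lem:local} to the union of the clusters, with $\Delta=d/8$. The minimum in that lemma is $\gtrsim g$, so $(sN')^2\gtrsim qK^3g$.

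Otherwise put $t=RL^2+1$ and $h=\lfloor K/(2t)\rfloor\ge2$. Cutting a span at its edges of positive slack divides the segment into at most $t$ flat segments. Divide these further into segments of $h$ marks. At most $th\le K/2$ marks are left over, so we obtain at least $t$ such segments. Lemma~\ref{lem:flat}, applied to $qt$ flat segments of $h$ marks, gives
\[
 sN'\gtrsim\min\{qK,\ q^{2/3}K^{4/3}R^{-2/3},\ q^{1/2}K^{8/5}R^{-11/10}\}.
\]
The lemma follows because $K/R^{11}=\Omega(g^5)$.
\end{proof}

\subsection{Repeated Approaches}

The next lemma says that if one line approaches another often enough, then on some stretch each can be rerouted along the other at almost no extra cost.

\begin{lemma}\label{lem:link}
Let $M=3L^2+1$. Let $a_1,b_1,\dots,a_M,b_M$ occur in this order on a line $\pi$, with repetitions allowed. Let $y_1,\dots,y_M$ lie on a line $\tau$ and satisfy
\[
 \rho(a_i,y_i)+\rho(y_i,b_i)\le\rho(a_i,b_i)+c\qquad(1\le i\le M).
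\]
Then there are indices $i$ and $j\ge i+3$ such that, with $c'=(1+1/L)c$,
\begin{align}
 \rho(a_i,y_i)+\rho(y_i,y_j)+\rho(y_j,b_j)&\le\rho(a_i,b_j)+c',\label{eq:link1}\\
 \rho(y_i,b_i)+\rho(b_i,a_j)+\rho(a_j,y_j)&\le\rho(y_i,y_j)+c'.\label{eq:link2}
\end{align}
\end{lemma}
\begin{proof}
For $x$ on $\pi$, let $|x|$ be its distance from the start of $\pi$. Put
\[
 \alpha_i=|a_i|+\rho(a_i,y_i),\qquad \beta_i=|b_i|-\rho(y_i,b_i),
\]
so that $\alpha_i\le\beta_i+c$. For $i<j$, the left side of \eqref{eq:link1} equals $\rho(a_i,b_j)+\alpha_i-\beta_j+\rho(y_i,y_j)$. The left side of \eqref{eq:link2} equals $\alpha_j-\beta_i$. The triangle inequality therefore gives $\beta_j-\alpha_i\le\rho(y_i,y_j)\le\alpha_j-\beta_i$, and so
\[
 |\rho(y_i,y_j)-(\beta_j-\beta_i)|\le c .
\]

Among the indices $1,4,\dots,M$, the Erd\H os--Szekeres theorem gives $L+1$ whose vertices $y_i$ occur monotonically on $\tau$. Let $t_i$ be the distance of $y_i$ from the first of these vertices. For selected $i<j$ we have $\rho(y_i,y_j)=t_j-t_i$. The $L+1$ numbers $t_i-\beta_i$ thus lie in an interval of length $c$, and two of them differ by at most $c/L$. For these two indices,
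\[
 |\rho(y_i,y_j)-(\beta_j-\beta_i)|\le c/L .
\]
Substituting into the two expressions above proves \eqref{eq:link1} and \eqref{eq:link2}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Assume \eqref{eq:standing}, fix the clusters and visits of Lemma~\ref{lem:clusters}, and put
\[
 T=gnd^3/p^2 .
\]
We show that $T\lesssim1$. Suppose for a contradiction that $T\ge L^{C}$, where $C$ is a sufficiently large absolute constant. No constant hidden in $\lesssim$ below depends on $C$. Set $\eta=1/(10(L+2))$.

\subsection{A Densest Set of Visits}

Suppose a nonempty set of $F'$ visits uses $N'$ clusters and $p'$ lines. Write $m'=kF'$ and $n'=sN'$, and define its \emph{density} to be
\[
 \frac{m'}{n'^{3/4}p'^{1/2}+n'} .
\]
Let $\cA$ be a set of visits of maximum density $\Psi$. Let it have $F$ visits, $N_1$ clusters and $p_1$ lines. Put $m_1=kF$, $n_1=sN_1$ and $d_1=m_1/n_1$.

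\begin{lemma}\label{lem:dense}
We have $d_1\gtrsim T^{1/4}$ and
\begin{equation}\label{eq:dense}
 \frac{F^2}{N_1p_1^2}\gtrsim\kappa T,\qquad
 \frac{n_1d_1^3}{p_1^2}\gtrsim\frac Tg,\qquad
 \frac{n_1d_1^4}{p_1^2}\gtrsim\frac{Td}{g}.
\end{equation}
Moreover, if a set of visits uses $N'$ clusters and has at least $\eta F/N_1$ visits in each, then the number $p'$ of its lines satisfies
\begin{equation}\label{eq:expand}
 p'^2\gtrsim p_1^2\,sN'/n_1 .
\end{equation}
\end{lemma}
\begin{proof}
Let $n_0=sN\le2p^2$ and $d_0=Dk/s$. Comparing $\cA$ with the set of all visits gives
\[
 n_1d_1^4/p_1^2\ge\Psi^4\ge n_0d_0^4/(81p^2).
\]
Since $d_1\le d_0$, it follows that $n_1d_1^i/p_1^2\ge n_0d_0^i/(81p^2)$ for $i=2,3,4$. By \eqref{eq:clusters}, $n_0d_0^i\gtrsim nd^i$, which gives the last two inequalities of \eqref{eq:dense}. For $i=2$, cancel the factor $k^2/s$ and use $ND^2\gtrsim\kappa gnd^3$ to get the first.

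We also have $d_1\ge\Psi\gtrsim T^{1/4}$, so $\eta\Psi\ge4$ for large $C$. Lemma~\ref{lem:ce} then gives $d_1\le2p_1/\sqrt{n_1}$. By the definition of density,
\begin{equation}\label{eq:ratio}
 d_1/\Psi\ge(p_1/\sqrt{n_1})^{1/2}\ge(d_1/2)^{1/2}.
\end{equation}
Hence $d_1\ge\Psi^2/2$, and so $\Psi\le\eta d_1/2$.

For a set as in the last statement, put $n'=sN'$. Maximality of $\Psi$ gives
\[
 \eta d_1n'\le\Psi(n'^{3/4}p'^{1/2}+n').
\]
Absorbing the last term and using \eqref{eq:ratio}, we get
\[
 p'\ge(\eta d_1/(2\Psi))^2\sqrt{n'}\ge(\eta^2/4)\,p_1\sqrt{n'/n_1}.\qedhere
\]
\end{proof}

\subsection{Windows and Witnesses}

The \emph{position} of a visit is its first marked vertex. Let $\ell$ be the power of two in $[F/p_1,2F/p_1)$. A line has at most one visit per cluster, so $\ell\le2^L$.

On each line, list the visits of $\cA$ in order of position. Cut the list into \emph{tracks} of $\ell$ \emph{slots}, each slot holding one visit. Complete the last track with empty slots, which take the position of its last visit. There are at most $2p_1$ tracks and at most $4F$ slots.

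The \emph{path} of an interval of slots is the subpath of its line between its first and last positions. A \emph{window} is an interval of slots whose size is a power of two.

Let $I$ be an interval whose path runs from $a$ to $b$. A subpath of a line, possibly a single vertex, is \emph{$c$-close} to $I$ if its ends can be named $y,y'$ so that
\begin{equation}\label{eq:close}
 \rho(a,y)+\rho(y,y')+\rho(y',b)\le\rho(a,b)+c .
\end{equation}
By the triangle inequality, this property survives enlarging $I$ or shrinking the subpath. A vertex within distance $r$ of a $c$-close vertex is $(c+2r)$-close.

With $M$ as in Lemma~\ref{lem:link}, define
\[
 \lambda=\frac{48M(L+1)}{\eta}\cdot\frac{p_1}{\ell},\qquad
 c_0=12R,\qquad c_{j+1}=(1+1/L)c_j+12R .
\]
For $j\le L+1$ we have $c_j=O(RL)$, and so $c_j\le RL^2$.

\begin{definition}[Witness]
Let $\cB\subseteq\cA$. A \emph{$j$-witness for $\cB$} is a window $I$ such that
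\begin{enumerate}
\item $|I|\ge2^j\kappa$, and $I$ holds a visit of $\cB$;
\item at least $\lambda|I|$ tracks hold a visit of $\cB$ whose position is $c_j$-close to $I$.
\end{enumerate}
\end{definition}

A witness for a subset of $\cB$ is also a witness for $\cB$.

\begin{lemma}\label{lem:witness}
For $0\le j\le L+1$, every $\cB\subseteq\cA$ with $|\cB|\ge10\eta(j+1)F$ has a $j$-witness.
\end{lemma}

\subsection{Proof of the Witness Lemma}

We use induction on $j$.

\paragraph{Base case.}
Some cluster contains at least $\eta F/N_1$ visits of $\cB$, and they lie on distinct tracks. Let $K$ be the least power of two with $K\ge\kappa$. Since $\lambda\lesssim p_1^2/F$, the first inequality of \eqref{eq:dense} gives $\lambda K\le\eta F/N_1$ for large $C$. In particular $\lambda K\le p_1$, so $K\le\ell$. Take a window of size $K$ holding one of these visits. All their positions are $12R$-close to it, so it is a $0$-witness.

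\medskip
For the inductive step, let $j\le L$ and $|\cB|\ge10\eta(j+2)F$.

\paragraph{Step 1: Find many disjoint witnesses.}
Let $\cB_1$ consist of the visits of $\cB$ in clusters that contain at least $\eta F/N_1$ visits of $\cB$. This discards at most $\eta F$ visits.

Call an interval of slots \emph{thin} if less than an $\eta$ fraction of its slots hold visits of $\cB_1$. Let $\cB_2$ consist of the visits of $\cB_1$ that lie in no thin interval. A minimal family of thin intervals with the same union as all of them covers each slot at most twice. So this discards at most $8\eta F$ further visits, and
\[
 |\cB_2|\ge10\eta(j+1)F+\eta F .
\]

Starting from $\cB_2$, repeatedly take a $j$-witness for the current set and delete the visits in that window. By induction, this can continue until at least $\eta F$ visits have been deleted. We obtain $j$-witnesses for $\cB_2$ that cover at least $\eta F$ slots. There are at most $L+1$ window sizes, so the witnesses of one size $K$ cover at least $\eta F/(L+1)$ slots. Keep a maximal disjoint family of these. Its total size is at least $\eta F/(3(L+1))$.

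An \emph{approach} is a pair $(I,\tau)$, where $I$ is a kept window and the track $\tau$ holds a visit of $\cB_2$ that is $c_j$-close to $I$. Fix one such visit for each approach. The number $X$ of approaches satisfies
\begin{equation}\label{eq:X}
 X\ge\frac{\lambda\eta F}{3(L+1)}\ge8Mp_1^2 .
\end{equation}

\paragraph{Step 2: Group approaches into links.}
Fix an ordered pair of tracks $(\pi,\tau)$, possibly equal. Represent an approach $(I,\tau)$ with $I$ on $\pi$ by a point of $\{1,\dots,\ell\}^2$. Its coordinates are the first slot of $I$ and the slot of the chosen visit. These points are distinct.

Process the dyadic squares of this grid in order of increasing size. If a square contains at least $M$ unused points, select $M$ of them as a \emph{group}, and declare all points of the square used. Each square has fewer than $4M$ unused points when it is processed, and fewer than $M$ points are unused at the end. There are at most $4p_1^2$ pairs of tracks. By \eqref{eq:X}, the total number of groups is at least
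\[
 (X-4Mp_1^2)/(4M)\ge X/(8M)\gtrsim\lambda F .
\]

Apply Lemma~\ref{lem:link} to each group, and write $c'=(1+1/L)c_j$. The lemma selects two approaches, with at least two other kept windows between their windows. Define three intervals:
\begin{itemize}
\item $J$ runs on $\pi$ from the start of the first selected window to the end of the second;
\item $J^\circ$ is $J$ with the two selected windows removed;
\item $J'$ runs on $\tau$ from one selected visit to the other.
\end{itemize}
By \eqref{eq:link1}, the path of $J'$ is $c'$-close to $J$. By \eqref{eq:link2}, the path of $J^\circ$ is $c'$-close to $J'$. All three intervals hold visits of $\cB_2$. Also $|J|\ge4K$ and $|J^\circ|\ge|J|/2$.

We turn the group into a \emph{link}, consisting of a \emph{base} and a \emph{carrier}. If $|J'|\ge|J|$, the base is $J$ and the carrier is $J'$. Otherwise the base is $J'$ and the carrier is $J^\circ$. Call these the two \emph{types} of link. The \emph{scale} of the link is the least power of two $K'\ge\max\{|J|,|J'|\}$. In both cases:
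\begin{itemize}
\item $4K\le K'\le\ell$;
\item the base has at most $K'$ slots, and the carrier has between $K'/4$ and $K'$ slots;
\item the path of the carrier is $c'$-close to the base.
\end{itemize}
The square that produced the link has side greater than $K$. So $|J|$ and $|J'|$ are at most twice this side, and the side is at least $K'/4$.

\paragraph{Step 3: Find a window with many carriers.}
For each $K'$, consider the windows of size $\min\{2K',\ell\}$ that start just after a multiple of $K'$. There are at most $4F/K'$ of them, and every base of scale $K'$ lies in one. By the pigeonhole principle, there are a scale $K'$ and such a window $I^*$ containing the bases of $\gtrsim\lambda K'$ links of scale $K'$. We may also require that these links have the same type. Finally, we may require that inequality \eqref{eq:close} for $I^*$ holds with $y$ the start of the carrier's path for all of them, or with $y$ its end for all of them.

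Each slot lies in the carriers of $O(L)$ of these links. Indeed, the links whose carriers contain a given slot come from a single ordered pair of tracks. Their selected points lie in a rectangle with sides $O(K')$. This rectangle meets $O(1)$ dyadic squares of each side at least $K'/4$, and each square produced at most one link.

A family of intervals covering each slot $O(L)$ times splits into $O(L)$ disjoint families. We can therefore choose $q\gtrsim\lambda K'$ pairwise disjoint carriers whose paths are $c'$-close to $I^*$.

\paragraph{Step 4: Count the lines near the carriers.}
Each carrier holds a visit of $\cB_2$, so it is not thin. Choose $\lceil\eta K'/4\rceil$ visits of $\cB_1$ in it. Their marks form a segment of size
\[
 \bar K=k\lceil\eta K'/4\rceil\ge\eta k\kappa\ge g^5/L^2 .
\]
The $q$ segments obtained in this way are disjoint.

Let $a$ be the first position of $I^*$. Inequality \eqref{eq:close} implies $\rho(a,y)+\rho(y,y')-\rho(a,y')\le c'$. So the carriers' paths have slack at most $c'$ for $\rho(a,\cdot)$, or they all do for $-\rho(a,\cdot)$. A segment's span extends at most $6R$ edges beyond its carrier's path. Its slack is thus at most $c'+12R=c_{j+1}\le RL^2$.

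Let $N'$ be the number of clusters containing the chosen visits. Put $\mu=p_1^2/m_1$ and $x=kK'$. Then $k\mu\lesssim\lambda\lesssim k\mu$, so $q\gtrsim\mu x$. Also $\bar K\gtrsim x$. Lemma~\ref{lem:volume} gives
\[
 sN'\gtrsim x^2\min\{\mu,\ (\mu/R)^{2/3},\ (g\mu)^{1/2}\}.
\]
Let $p'$ be the number of lines with a visit of $\cB_1$ in these clusters. By the definition of $\cB_1$, inequality \eqref{eq:expand} applies and gives $p'^2\gtrsim\mu d_1\,sN'$. Consequently
\[
 \Big(\frac{p'}{\lambda K'}\Big)^2
 \gtrsim\frac{d_1\,sN'}{\mu x^2}
 \gtrsim\min\Big\{d_1,\ \Big(\frac{d_1^3}{\mu R^2}\Big)^{1/3},\ \Big(\frac{gd_1^2}{\mu}\Big)^{1/2}\Big\}.
\]
By \eqref{eq:dense},
\[
 \frac{d_1^3}{\mu}=\frac{n_1d_1^4}{p_1^2}\gtrsim\frac{Td}{g},\qquad
 \frac{d_1^2}{\mu}=\frac{n_1d_1^3}{p_1^2}\gtrsim\frac Tg .
\]
Since $d\ge gR^2$ and $d_1\gtrsim T^{1/4}$, the minimum is $\gtrsim T^{1/4}$. For large $C$ we conclude that $p'\ge2\lambda K'\ge\lambda|I^*|$.

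Every vertex of these $N'$ clusters is within distance $6R$ of a carrier's path, so it is $c_{j+1}$-close to $I^*$. Thus at least $\lambda|I^*|$ tracks hold a visit of $\cB$ that is $c_{j+1}$-close to $I^*$. The window $I^*$ contains a base, so it holds a visit of $\cB$. Its size is at least $K'\ge4K\ge2^{j+1}\kappa$. Hence $I^*$ is a $(j+1)$-witness for $\cB$.

The hidden constants in this step do not depend on $j$, so one choice of $C$ works for all levels. This proves Lemma~\ref{lem:witness}.\qed

\subsection{Completing the Proof}\label{sec:close}

Apply Lemma~\ref{lem:witness} with $j=L+1$ and $\cB=\cA$. It gives a window of size at least $2^{L+1}>\ell$, which is impossible. So \eqref{eq:standing} implies $T\lesssim1$, that is, $d^{385/128}\lesssim p^2/n$. Since $128/385=1/3-\varepsilon$,
\[
 m=nd\lesssim n\,(p^2/n)^{1/3-\varepsilon}=n^{2/3+\varepsilon}p^{2/3-2\varepsilon}.
\]

It remains to treat the cases excluded by \eqref{eq:standing}, for $n^{1/2}\le p\le n^{3/2}$. If $g<L$, then $m\lesssim n$, which is within the bound. If $m<8pR$ and $g\ge L$, then
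\[
 d^{117/128}\le16p/n\le16(p^2/n)^{1/4},
\]
where the last inequality uses $p\le n^{3/2}$. This also suffices, because $32/117<128/385$. Theorem~\ref{thm:main} follows.\qed

\section{Pairwise Additive $+4$ Spanners}\label{sec:spanner}

We use the following sampling reduction from \cite[Section~8.1]{CCTY26}, which builds on \cite{Kav17,Bod22}.

\begin{lemma}[\cite{CCTY26}]\label{lem:sampling}
For every set of $p$ demands and every $x\ge1$, there are a subgraph $J_0\subseteq G$ with $O(nx)$ edges and a set $S$ of at most $p/x^2$ vertices with the following property. The union of $J_0$ with any distance preserver for the reachable pairs of $S\times S$ has additive error at most $4$ on at least half of the demands.
\end{lemma}

\begin{corollary}
Every set of $p$ demands in an $n$-vertex undirected unweighted graph has a pairwise $+4$ spanner with $\Ot(n+n^{10/11}p^{4/11})$ edges.
\end{corollary}
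\begin{proof}
Apply Lemma~\ref{lem:sampling} with $x=\max\{1,n^{-1/11}p^{4/11}\}$. By Corollary~\ref{cor:conj}, the pairs of $S\times S$ have a preserver with $\Ot(n+n^{2/3}(p^2/x^4)^{2/3})=\Ot(nx)$ edges. Repeat on the unsatisfied demands, and take the union of the subgraphs from all $O(\log n)$ rounds.
\end{proof}

\end{document}
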